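# The high-dimensional threshold for 1-independent percolation is 4 − 2√3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p^+(G)$ be the threshold above which every 1-independent bond percolation model on $G$ percolates. In 2012 Balister and Bollobás asked for the value of $\lim_{d\to\infty}p^+(\mathbb Z^d)$. We prove that it is $4-2\sqrt3$, as conjectured by Falgas-Ravry and Pfenninger. We also prove that the 1-independent threshold for a giant component in the hypercube is $1/2$. Finally, we show that a conjecture of Falgas-Ravry and Pfenninger on the size of this component is true for every $p>4-2\sqrt3$ and false for every $p\in(1/2,\,4-2\sqrt3]$.

## 1. Introduction

A bond percolation model on a graph $G$ is a probability measure on configurations $\omega\in\{0,1\}^{E(G)}$. Edges with $\omega(e)=1$ are *open*, and the components of the open subgraph are *clusters*. The model is *1-independent* if its restrictions to any two vertex-disjoint edge sets are independent. It *percolates* if there is an infinite cluster with positive probability.

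Let $\mathcal P(G,p)$ be the class of 1-independent models in which every edge is open with probability at least $p$, and put
$$p^+(G)=\sup\{p:\text{ some model in }\mathcal P(G,p)\text{ does not percolate}\}.$$
This quantity is also written $p_{\max}(G)$ or $p_{1,c}(G)$. It is important because renormalisation arguments produce 1-independent models [4]. Throughout, $Q_n$ is the $n$-dimensional hypercube, $\times$ is the Cartesian product, and
$$p_*=4-2\sqrt3=0.5358\ldots,\qquad \theta(p)=\frac{1+\sqrt{2p-1}}2 .$$

### Previous results

Balister and Bollobás [3] observed that $p^+(\mathbb Z^d)$ is non-increasing in $d$ and asked for its limit. The following was known.

* Day, Falgas-Ravry and Hancock [6] proved that $p^+(\mathbb Z^d)\ge p_*$ for all $d\ge2$.
* Falgas-Ravry and Pfenninger [8] proved that $p^+(\mathbb Z^2\times K_n)\to p_*$, and extended this to pseudorandom graphs in place of $K_n$. They conjectured the same for $\mathbb Z^2\times Q_n$, which is a subgraph of $\mathbb Z^{n+2}$.
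* The best upper bound was $\lim_d p^+(\mathbb Z^d)\le0.5847$, due to Balister, Johnston, Savery and Scott [5].
* Köhler-Schindler and Sulser [10] showed that the threshold drops to $O(1/d)$ if the models are also required to be positively associated.

Following [5], let $p_{\rm giant}$ be the infimum of those $p$ for which there is $c>0$ such that, uniformly over $\mathcal P(Q_n,p)$, a cluster of size at least $c2^n$ exists with probability $1-o(1)$. The best known bounds were $1/2\le p_{\rm giant}\le0.5847$ [3, 5].

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all $n\ge2$,
$$p_*\le p^+(\mathbb Z^{n+2})\le p^+(\mathbb Z^2\times Q_n)\le p_*+C\,\frac{\log n}{\sqrt n}.$$
In particular, $\lim_{d\to\infty}p^+(\mathbb Z^d)=4-2\sqrt3$.

The first inequality is from [6], and the second follows by restricting a model to a subgraph. The third is new.

**Theorem 2.** For every $p>1/2$ there is $c(p)>0$ with the following property. For all large $n$, every model in $\mathcal P(Q_n,p)$ has a cluster of size at least $c(p)2^n$ with probability at least $1-\exp(-2^n/n^6)$. Hence $p_{\rm giant}=1/2$.

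In Newman's two-state model, each vertex independently takes one of two states, with probabilities $\theta(p)$ and $1-\theta(p)$. An edge is open when its ends agree. This model lies in $\mathcal P(Q_n,p)$, and with high probability its clusters have at most $(\theta(p)+o(1))2^n$ vertices. Falgas-Ravry and Pfenninger [8] conjectured that, for each $p>1/2$, every model in $\mathcal P(Q_n,p)$ has a cluster of size $(\theta(p)-o(1))2^n$ with high probability. We decide this for every $p$.

**Theorem 3.**

(a) If $p>p_*$, then for large $n$ every model in $\mathcal P(Q_n,p)$ has a cluster of size at least $(\theta(p)-o(1))2^n$ with probability at least $1-\exp(-2^n/n^6)$. The $o(1)$ does not depend on the model.

(b) If $1/2<p\le p_*$, there are $\theta'<\theta(p)$ and models in $\mathcal P(Q_n,p)$ in which, with probability $1-o(1)$, all clusters have size at most $\theta'2^n$.

### Idea of the proof

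To show that large clusters merge, we colour the clusters arbitrarily and show that one colour must dominate. The classical argument for the hypercube [1] takes a union bound over such colourings and then sprinkles extra edges. A general 1-independent model admits no sprinkling, so we instead condition on the existence of a bad colouring.

Partition the cube into parallel subcubes. Their internal configurations are independent. They contain few large clusters in total, so we can fix the colours of these clusters at a small cost in probability. A further conditioning, of comparable cost, makes the colours of any two vertices in different subcubes nearly independent. Because the total cost is small, almost every edge is still open with probability nearly $p$.

The conditioned measure therefore behaves locally like a model with independent vertex colours. An inequality on a single edge shows that for $p>1/2$ most vertices have a leading colour. An inequality on a 4-cycle shows that for $p>p_*$ the leading colour cannot change along an edge. The exceptional vertices have density about $(\log n)/n$, whereas separating the cube into large pieces requires density of order $1/\sqrt n$.

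**Conventions and standard tools.** Logarithms are natural unless marked otherwise. We write $V=\{-1,1\}^n$ for the vertex set of $Q_n$, and $N=2^n$. The neighbour of $u$ in direction $j$ is $u^j$. A *facet* is a set $\{u:u_j=1\}$ or $\{u:u_j=-1\}$. Besides the lower bounds quoted above, we use four standard results.

* Pinsker's inequality: $\mathrm{KL}(\mu\|\mu')\ge2\,d_{\rm TV}(\mu,\mu')^2$.
* The edge-isoperimetric inequality: a subgraph of a hypercube with $m$ vertices has average degree at most $\log_2m$.
* Bonami's hypercontractive inequality $\|T_\rho g\|_2\le\|g\|_{1+\rho^2}$ [13], where $T_\rho$ is defined in §2.3.
* The bound $p^+(\mathbb Z^2)\le0.8639$ [4]. Any bound below $1$ would suffice.

## 2. Three lemmas

### 2.1 Restoring independence after conditioning

Let $P$ be a probability measure on a finite set, and let $Y=(Y_1,\dots,Y_m)$ have independent coordinates under $P$. For an event $\mathcal E$ of positive probability, let $P_{\mathcal E}=P(\cdot\mid\mathcal E)$, and let $H_{\mathcal E}$ denote entropy under $P_{\mathcal E}$. Define the *cost* and the *total correlation* by
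$$\ell(\mathcal E)=\log\frac1{P(\mathcal E)},\qquad \mathrm{TC}(\mathcal E)=\sum_kH_{\mathcal E}(Y_k)-H_{\mathcal E}(Y)\ge0 .$$
Using superscripts for laws, we have
$$\mathrm{TC}(\mathcal E)+\sum_k\mathrm{KL}\big(P_{\mathcal E}^{Y_k}\,\big\|\,P^{Y_k}\big)=\mathrm{KL}\big(P_{\mathcal E}^{Y}\,\big\|\,P^{Y}\big)\le\ell(\mathcal E).\tag{1}$$
The equality holds because $P^Y$ is a product measure. The inequality holds because $P_{\mathcal E}\le P/P(\mathcal E)$ pointwise.

The next lemma is a variant of the pinning lemma of Montanari [12] and Raghavendra and Tan [14]; see [2] for related entropy decrement arguments. We need two features: it controls every pair, and its cost is proportional to the initial cost.

**Lemma 4.** Let $(X_u)$ be random variables, each taking at most four values, where $X_u$ is a function of the single coordinate $Y_{k(u)}$. Let $P(\mathcal A)>0$ and $0<\delta\le1$. Then there is an event $\mathcal E\subseteq\mathcal A$ with
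$$\ell(\mathcal E)\le3\delta^{-2}\ell(\mathcal A)$$
such that, whenever $k(u)\ne k(v)$, the law of $(X_u,X_v)$ under $P_{\mathcal E}$ is within total variation distance $\delta$ of the product of its marginals.

*Proof.* Put $\lambda=\delta^2/2$. Among the events $\mathcal E\subseteq\mathcal A$ of positive probability, choose one minimising $\mathrm{TC}(\mathcal E)+\lambda\ell(\mathcal E)$. Comparing with $\mathcal A$ and using (1) gives $\lambda\ell(\mathcal E)\le(1+\lambda)\ell(\mathcal A)$. This implies the bound on $\ell(\mathcal E)$.

Suppose $k(u)\ne k(v)$, and write $H=H_{\mathcal E}$. Partition $\mathcal E$ according to the value of $Z=(X_u,X_v)$, and average over the parts with their $P_{\mathcal E}$-probabilities as weights. The average of $\ell$ is
$$\ell(\mathcal E)+H(Z)\le\ell(\mathcal E)+\log16 .$$
The average of $\mathrm{TC}$ is $\sum_kH(Y_k\mid Z)-H(Y\mid Z)$. Here $H(Y\mid Z)=H(Y)-H(Z)$, and
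$$H(Y_{k(u)}\mid Z)\le H(Y_{k(u)}\mid X_u)=H(Y_{k(u)})-H(X_u).$$
The same holds for $v$, and $H(Y_k\mid Z)\le H(Y_k)$ for every other $k$. So the average of $\mathrm{TC}$ is at most $\mathrm{TC}(\mathcal E)-I$, where $I=H(X_u)+H(X_v)-H(Z)$ is the mutual information of $X_u$ and $X_v$.

Minimality now gives $I\le\lambda\log16\le2\delta^2$. Pinsker's inequality finishes the proof. ∎

### 2.2 The two local inequalities

A *profile* is a vector $x\in[0,1]^3$ with $x(1)+x(2)+x(3)\le1$. It has *leading colour* $c$ if $x(c)>1/2$. For profiles $x,y$ put
$$\operatorname{ag}(x,y)=\sum_cx(c)y(c),\qquad \operatorname{dis}(x,y)=\sum_{c\ne c'}x(c)y(c').$$
Part (b) below is a bipartite counterpart of the optimisation problem in [8].

**Lemma 5.** Let $q>1/2$.

(a) If $\operatorname{ag}(x,x')\ge q$, then $x$ and $x'$ have a common leading colour $c$. Moreover $x(c),x'(c)\ge q$ and $x(c)+x'(c)\ge2\theta(q)$.

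(b) Suppose that
$$\operatorname{ag}(x,x'),\ \operatorname{ag}(y,y')\ge q,\qquad \operatorname{dis}(x,y),\ \operatorname{dis}(x',y')\le1-q,$$
and that $x$ and $y$ have different leading colours. Then $q\le p_*$.

*Proof.* (a) Since $\operatorname{ag}(x,x')\le\max_cx(c)$, some $c$ has $x(c)\ge q$. Also $q\le x(c)x'(c)+(1-x(c))(1-x'(c))$, which rearranges to
$$(2x(c)-1)(2x'(c)-1)\ge2q-1 .$$
The first factor lies in $(0,1]$, so $x'(c)\ge q$. The bound on the sum follows from the AM–GM inequality.

(b) Call the leading colour of $x$ red, and merge the other two colours into blue. Merging does not decrease $\operatorname{ag}$ and does not increase $\operatorname{dis}$. Now $x,x'$ have leading colour red, and $y,y'$ have leading colour blue.

To a profile with red and blue masses $r,b$, associate $t=r+b$ and $m=|r-b|$. The hypotheses give
$$t_xt_{x'}+m_xm_{x'}\ge2q,\qquad t_yt_{y'}+m_ym_{y'}\ge2q,$$
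$$t_xt_y+m_xm_y\le2(1-q),\qquad t_{x'}t_{y'}+m_{x'}m_{y'}\le2(1-q).$$
Let $\xi=(\sqrt{t_xt_{x'}},\sqrt{m_xm_{x'}})$ and $\zeta=(\sqrt{t_yt_{y'}},\sqrt{m_ym_{y'}})$. Both vectors lie in the triangle $0\le m\le t\le1$ and have length at least $\sqrt{2q}$. By Cauchy–Schwarz, $\xi\cdot\zeta\le2(1-q)$.

Shrink both vectors to length $\sqrt{2q}$. This does not increase their inner product. They now lie on the circular arc from $(1,\sqrt{2q-1})$ to $(\sqrt q,\sqrt q)$, so their inner product is at least that of these two endpoints. Hence
$$\sqrt q\,\big(1+\sqrt{2q-1}\big)\le2(1-q).$$
The left side is increasing in $q$ and the right side is decreasing. Since $\sqrt{p_*}=\sqrt3-1$ and $\sqrt{2p_*-1}=2-\sqrt3$, both sides equal $4\sqrt3-6$ at $q=p_*$. ∎

### 2.3 Isoperimetry

Inner products and norms of functions on $V$ refer to the uniform measure. For $0\le\rho\le1$, the noise operator is $T_\rho g(u)=\mathbb E\,g(U)$, where $U\in V$ has independent coordinates with $\mathbb EU_i=\rho u_i$. It multiplies the Fourier character $\prod_{i\in S}u_i$ by $\rho^{|S|}$.

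The next lemma is a form of the robust Talagrand inequality [9, 7]. We include a semigroup proof in the style of Ledoux [11].

**Lemma 6.** Let $f:V\to\{-1,1\}$. Assign each edge on which $f$ is non-constant to one of its ends, and let $a(u)$ be the number of edges assigned to $u$. Then, for $0\le\rho\le1$,
$$1-\langle f,T_\rho f\rangle\le2\arccos(\rho)\cdot\frac1N\sum_u\sqrt{a(u)} .$$

*Proof.* Let $\partial_if(u)=u_i\big(f(u)-f(u^i)\big)/2$. The Fourier expansion gives
$$\frac d{d\rho}\langle f,T_\rho f\rangle=\sum_i\langle\partial_if,T_\rho\partial_if\rangle .$$
Fix $u$ and $\rho<1$, and let $U$ be as above. The variables $(U_i-\rho u_i)/\sqrt{1-\rho^2}$ are orthonormal. The inner product of the $i$th one with $f(U)$ is $\sqrt{1-\rho^2}\,T_\rho\partial_if(u)$. By Bessel's inequality,
$$\sum_i\big(T_\rho\partial_if(u)\big)^2\le\frac1{1-\rho^2}.$$

Neither $\partial_if$ nor $T_\rho\partial_if$ depends on $u_i$, and $|\partial_if(u)|$ is the indicator that $f(u)\ne f(u^i)$. So the derivative is at most
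$$\frac2N\sum_u\ \sum_{i:\ uu^i\text{ is assigned to }u}|T_\rho\partial_if(u)|\ \le\ \frac2{\sqrt{1-\rho^2}}\cdot\frac1N\sum_u\sqrt{a(u)} .$$
Integrate from $\rho$ to $1$. ∎

Taking $\rho=0$ and $f=2\cdot\mathbf 1_S-1$ gives the familiar vertex-isoperimetric bound:
$$\text{if }|S|\le N/2\text{ and every edge leaving }S\text{ ends in }B,\text{ then }|S|\le2\sqrt n\,|B|.\tag{2}$$

## 3. The structure of cluster colourings

A *colouring* of a configuration $\omega$ on $Q_n$ is a map $\chi:V\to\{1,2,3\}$ that is constant on every cluster. Given $\gamma>0$, define its *local majority* $\sigma_\chi:V\to\{0,1,2,3\}$ as follows. Put $\sigma_\chi(u)=c$ if at least $(\frac12+\gamma)n$ neighbours of $u$ have colour $c$. Put $\sigma_\chi(u)=0$ if there is no such colour.

**Proposition 7.** For every $\gamma\in(0,1/16]$ there are $C$ and $n_0$ with the following property. Let
$$n\ge n_0,\qquad p\ge\tfrac12+8\gamma,\qquad 0<\eta\le\gamma,\qquad 1/\eta\le h\le n,\qquad q=p-3\eta,$$
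and let $P\in\mathcal P(Q_n,p)$. With probability at least $1-N\exp(-N/h^5)$, for every colouring $\chi$ of $\omega$ there is a set $B\subseteq V$ such that:

1. $|B|\le CN\dfrac{\log h}{\eta h}$, and $\sigma_\chi\ne0$ outside $B$.
2. At most $CN\dfrac{\log h}{\eta}$ edges $uv$ with $u,v\notin B$ have $\sigma_\chi(u)\ne\sigma_\chi(v)$. If $q>p_*$, there are no such edges.
3. $\chi(u)=\sigma_\chi(u)$ for at least $\Big(\theta(q)-\dfrac C{\eta\sqrt h}\Big)N$ vertices $u$.

*Proof.* Implicit constants depend only on $\gamma$. In particular they do not depend on $C$, which is chosen at the end. Note that $h\ge16$ and $q>1/2$. Put
$$s=h^5,\qquad L=56\gamma^{-1}\log_2h,\qquad\beta=\frac{\log h}{\eta h}.$$

**Step 1: fibres.** A set of directions $D\subseteq\{1,\dots,n\}$ partitions $Q_n$ into subcubes spanned by those directions. We call them *fibres*. An edge is *transversal* if its direction is not in $D$.

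A *fibre cluster* is a cluster of the restriction of $\omega$ to a fibre. A fibre cluster, and each of its vertices, is *heavy* if the fibre cluster has at least $s$ vertices, and *light* otherwise. Let $F_D(\omega)$ be the set of open edges of $Q_n$ with at least one light end. Say that $D$ *suits* $\omega$ if
$$|D|\le2\gamma n\quad\text{and}\quad|F_D(\omega)|\le LN .$$

We claim that every $\omega$ is suited by two disjoint sets. Fix $\omega$, and put each direction in $D$ independently with probability $\gamma$. Let $d(u)$ be the open degree of $u$, and let $d_D(u)\sim\mathrm{Bin}(d(u),\gamma)$ be its open degree inside its fibre. Then
$$|F_D(\omega)|\le\frac2\gamma\sum_{u\text{ light}}d_D(u)+\sum_ud(u)\,\mathbf 1\{d_D(u)<\gamma d(u)/2\}.$$
The first sum is at most $N\log_2s$, by the edge-isoperimetric inequality applied to each light fibre cluster. Each term of the second sum has expectation at most $4/\gamma$, by Chebyshev's inequality. Hence
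$$\mathbb E|F_D(\omega)|\le(10\log_2h+4)N/\gamma\le LN/4 .$$
Also, $|D|>2\gamma n$ has probability at most $1/(\gamma n)<1/4$. So $D$ suits $\omega$ with probability greater than $1/2$. Since $2\gamma\le1$, we can couple two copies of $D$ to be disjoint. With positive probability both suit $\omega$, which proves the claim.

Call $\chi$ *$D$-regular* if some $B$ satisfies conclusions 1–3 with $C/2$ in place of $C$, and with conclusion 2 restricted to transversal edges. If $\chi$ is regular for two disjoint sets of directions, then the union of the two sets $B$ satisfies 1–3 as stated, because every edge is transversal for at least one of them.

There are $N$ choices of $D$. It therefore suffices to fix $D$ and show that the event
$$\mathcal A=\{\omega: D\text{ suits }\omega,\text{ and some colouring of }\omega\text{ is not }D\text{-regular}\}$$
has probability less than $e^{-N/s}$. Suppose that it does not. For each $\omega\in\mathcal A$, choose a colouring $\chi_\omega$ that is not $D$-regular. We will find $\omega\in\mathcal A$ for which $\chi_\omega$ is $D$-regular, a contradiction.

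**Step 2: conditioning.** Fix an ordering of $V$, and list the heavy fibre clusters of each fibre in order of their least vertices. For $\omega\in\mathcal A$, record their $\chi_\omega$-colours as a word of length $\lfloor2^{|D|}/s\rfloor$, padded with 1s if necessary. Over all fibres these words have at most $N/s$ letters. So one fixed system of words occurs on an event $\mathcal A'\subseteq\mathcal A$ with
$$P(\mathcal A')\ge3^{-N/s}P(\mathcal A)\ge e^{-3N/s}.$$

Use this fixed system to define $X_u(\omega)\in\{0,1,2,3\}$ for *all* configurations $\omega$. If $u$ is light, put $X_u=0$. If $u$ lies in the $k$th heavy fibre cluster of its fibre, let $X_u$ be the $k$th letter of that fibre's word. Then $X_u$ is a function of the configuration inside the fibre of $u$. On $\mathcal A'$ we have $X_u=\chi_\omega(u)$ for every heavy $u$.

The fibres are vertex-disjoint, so their internal configurations are mutually independent under $P$. Lemma 4 with $\delta=1/h$ gives an event $\mathcal E\subseteq\mathcal A'$ with
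$$\ell(\mathcal E)\le9h^2N/s=9N/h^3 .$$
Write $\nu=P(\cdot\mid\mathcal E)$. For $u,v$ in different fibres,
$$d_{\rm TV}\big(\nu^{(X_u,X_v)},\ \nu^{X_u}\otimes\nu^{X_v}\big)\le1/h\le\eta.\tag{3}$$
Define the profile $x_u$ by $x_u(c)=\nu(X_u=c)$ for $c=1,2,3$.

**Step 3: edge probabilities under $\nu$.** Take a maximal matching $M$ among the edges $e$ with $\nu(e\text{ open})<p-\eta$, and let $B_1$ be its vertex set. The states of the edges of $M$ are independent under $P$. Applying (1) to them, together with Pinsker's inequality, gives $2\eta^2|M|\le\ell(\mathcal E)$. Since $\eta\ge1/h$,
$$|B_1|\le9N/h .$$
By maximality, every edge avoiding $B_1$ is open with $\nu$-probability at least $p-\eta$.

Put $w(e)=\nu(e\in F_D(\omega))$. Since $D$ suits every $\omega\in\mathcal E$, we have $\sum_ew(e)\le LN$.

Let $uv$ be a transversal edge avoiding $B_1$. On $\mathcal E$, if $uv$ is open, then either $uv\in F_D(\omega)$ or $X_u=X_v\ne0$. Also on $\mathcal E$, if $X_u$ and $X_v$ are non-zero and different, then $uv$ is closed. By (3),
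$$\operatorname{ag}(x_u,x_v)\ge p-2\eta-w(uv),\tag{4}$$
$$\operatorname{dis}(x_u,x_v)\le1-p+2\eta\le1-q.\tag{5}$$

Call a transversal edge $e$ *strong* if it avoids $B_1$ and $w(e)\le\eta$. Call the other transversal edges *weak*. Since $h\le n$, the number of weak edges is at most
$$n|B_1|+LN/\eta=O(\beta nN).\tag{6}$$
Let $B_2$ consist of $B_1$ and all vertices incident to more than $\gamma n$ weak edges. Then $|B_2|=O(\beta N)$, and every vertex outside $B_2$ is incident to at least $(1-3\gamma)n>n/2$ strong edges.

**Step 4: leading colours.** By (4), every strong edge $uv$ has $\operatorname{ag}(x_u,x_v)\ge q$. By Lemma 5(a), if $u$ is incident to a strong edge, then $x_u$ has a leading colour $\tau(u)$, and $\nu(X_u=\tau(u))\ge q$. Moreover, $\tau$ takes the same value at the two ends of a strong edge.

Let $uv$ be a transversal edge with $u,v\notin B_2$ and $\tau(u)\ne\tau(v)$. It avoids $B_1$ and is not strong, so $w(uv)>\eta$. Hence there are at most $LN/\eta$ such edges.

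If $q>p_*$, there are none. Indeed, suppose $uv$ is one. Both $u$ and $v$ have more than $n/2$ strong edges, so there is a direction $j$ for which $uu^j$ and $vv^j$ are both strong. This is not the direction of $uv$, since $uv$ is not strong. Thus $u^jv^j$ is an edge parallel to $uv$. It is transversal and avoids $B_1$. By (4) and (5), Lemma 5(b) applies to
$$(x,x',y,y')=(x_u,x_{u^j},x_v,x_{v^j})$$
and gives $q\le p_*$.

**Step 5: the leading colour is the local majority.** For $u\notin B_2$, let $Z_u$ count the strong edges $uv$ with $X_v=\tau(u)$. Then
$$\mathbb E_\nu Z_u\ge q(1-3\gamma)n\ge(p-6\gamma)n\ge(\tfrac12+2\gamma)n .$$
The transversal neighbours of $u$ lie in distinct fibres, so (3) gives
$$\operatorname{Var}_\nu Z_u\le n+n^2/h\le2n^2/h .$$
On $\mathcal E$, if $Z_u\ge(\frac12+\gamma)n$, then $\sigma_{\chi_\omega}(u)=\tau(u)$. By Chebyshev's inequality, the set
$$B_3(\omega)=\{u\notin B_2:\ \sigma_{\chi_\omega}(u)\ne\tau(u)\}$$
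has expected size at most $2N/(\gamma^2h)$ under $\nu$. Hence, with $\nu$-probability at least $2/3$,
$$|B_3(\omega)|\le6N/(\gamma^2h).\tag{7}$$

Next let $W$ count the vertices $u\notin B_2$ with $X_u=\tau(u)$. By (6), some transversal direction contains only $O(\beta N)$ weak edges. The strong edges of that direction which avoid $B_2$ form a matching that covers all but $O(\beta N)$ vertices. Summing the last inequality of Lemma 5(a) over this matching gives
$$\mathbb E_\nu W\ge(\theta(q)-O(\beta))N .$$
By (3) and $|D|\le n/8$, we have $\operatorname{Var}_\nu W\le2^{|D|}N+N^2/h\le2N^2/h$. So, with $\nu$-probability at least $7/9$,
$$W\ge\big(\theta(q)-O(\beta)-3/\sqrt h\big)N.\tag{8}$$

Choose $\omega\in\mathcal E$ satisfying both (7) and (8), and put $B=B_2\cup B_3(\omega)$. Then $|B|=O(\beta N)$, and $\sigma_{\chi_\omega}=\tau\ne0$ outside $B$. This gives conclusion 1. Step 4 gives conclusion 2 for transversal edges. Finally, $\chi_\omega=\sigma_{\chi_\omega}$ on at least $W-|B_3(\omega)|$ vertices. Since $\beta\le1/(\eta\sqrt h)$, this gives conclusion 3.

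Thus $\chi_\omega$ is $D$-regular if $C$ is large enough in terms of $\gamma$. This is the required contradiction. ∎

## 4. Above $4-2\sqrt3$: proofs of Theorems 1 and 3(a)

In this section fix $\gamma=1/250$, so that $\frac12+8\gamma<p_*$. Let $C\ge1$ be the corresponding constant in Proposition 7, and put $K=20C/\gamma$.

**Lemma 8.** Let $n$ be sufficiently large, and suppose that
$$K\frac{\log n}{\sqrt n}\le\eta\le\gamma,\qquad p>p_*+3\eta .$$
Put $\varepsilon=5C\log n/(\eta\sqrt n)$. In every model in $\mathcal P(Q_n,p)$, with probability at least $1-\exp(-N/n^6)$, there is a cluster that contains more than half of every facet and has at least $(\theta(p-3\eta)-2\varepsilon)N$ vertices.

*Proof.* Note that $\varepsilon\le\gamma/4$. Apply Proposition 7 with $h=n$, and fix a configuration for which its conclusion holds.

Let $\chi$ be any colouring, with its set $B$. For $c=1,2,3$ put $S_c=\{u\notin B:\sigma_\chi(u)=c\}$. These sets partition $V\setminus B$. By conclusion 2, every edge leaving $S_c$ ends in $B$. Applying (2) to the two smallest of them shows that there is a colour $c(\chi)$ such that $\sigma_\chi=c(\chi)$ on all but
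$$|B|+4\sqrt n\,|B|\le\varepsilon N$$
vertices.

Consider any facet. At least a fraction $1-2\varepsilon$ of its vertices have at least $(\frac12+\gamma)n-1$ neighbours of colour $c(\chi)$ inside the facet. By double counting, the proportion of the facet that has colour $c(\chi)$ is at least
$$(1-2\varepsilon)\big(\tfrac12+\gamma-\tfrac1n\big)>\tfrac12 .$$
So in every colouring, one colour occupies more than half of every facet.

It follows that some cluster $\mathcal C$ has more than $N/2$ vertices. Otherwise, start from the partition into clusters, and merge the two smallest parts as long as there are at least four parts. No part ever exceeds $N/2$ vertices. We end with a colouring in which no colour has a strict majority, which is impossible.

Now give $\mathcal C$ colour 1 and all other vertices colour 2. For this colouring $c(\chi)=1$, so $\mathcal C$ contains more than half of every facet. By conclusion 3,
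$$|\mathcal C|\ge\Big(\theta(p-3\eta)-\frac C{\eta\sqrt n}-\varepsilon\Big)N\ge(\theta(p-3\eta)-2\varepsilon)N .\qquad∎$$

**Proof of Theorem 3(a).** Apply Lemma 8 with $\eta=n^{-1/4}$. ∎

**Proof of Theorem 1.** Only the last inequality needs proof, and by enlarging its constant we may assume that $n$ is large. We renormalise using the "left meets right" event of [8].

Let $\eta=K\log(n+1)/\sqrt{n+1}$ and $p>p_*+3\eta$, and take any model in $\mathcal P(\mathbb Z^2\times Q_n,p)$. For an edge $zz'$ of $\mathbb Z^2$, the subgraph $\{z,z'\}\times Q_n$ is a copy of $Q_{n+1}$. Call $zz'$ *good* if the configuration restricted to this subgraph has a cluster containing more than half of $\{z\}\times Q_n$ and more than half of $\{z'\}\times Q_n$.

Vertex-disjoint sets of edges of $\mathbb Z^2$ correspond to vertex-disjoint subgraphs of $\mathbb Z^2\times Q_n$. So the good edges form a 1-independent model on $\mathbb Z^2$. By Lemma 8, each edge is good with probability at least $0.9>p^+(\mathbb Z^2)$. Hence, with positive probability, there is an infinite path of good edges.

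The clusters witnessing two consecutive good edges $zz'$ and $z'z''$ each contain more than half of $\{z'\}\times Q_n$, so they intersect. An infinite good path therefore yields an infinite cluster. Thus $p^+(\mathbb Z^2\times Q_n)\le p_*+3\eta$. ∎

## 5. Above $1/2$: proof of Theorem 2

For $p\le p_*$ the local majority can change along edges. We use Proposition 7 at all scales $h$ to show that it is nevertheless stable under noise.

Let $\gamma=\eta=(p-\frac12)/8$. Implicit constants now depend only on $p$. Put $h_j=2^j/\gamma$ for $0\le j\le J$, where $J$ is chosen so that $n/2<h_J\le n$. For large $n$, the conclusion of Proposition 7 holds for all the $h_j$ simultaneously with probability at least
$$1-nN\exp(-N/n^5)\ge1-\exp(-N/n^6).$$
Fix a configuration for which it does.

Let $\chi$ be any colouring that uses only two colours, which we rename $+1$ and $-1$. Let $B^{(j)}$ be its exceptional set at scale $h_j$. Put
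$$A\chi(u)=\frac1n\sum_i\chi(u^i),\qquad f=\operatorname{sign}(A\chi),$$
with $\operatorname{sign}0=1$. Outside $B^{(j)}$ we have $f=\sigma_\chi$ and $|A\chi|\ge2\gamma$.

Call an edge *cut* if $f$ is non-constant on it. By Proposition 7, $|B^{(j)}|=O(N\log h_j/h_j)$, and only $O(N\log h_j)$ cut edges avoid $B^{(j)}$. We assign each cut edge to one of its ends as follows.

* If it meets none of the sets $B^{(j)}$, assign it arbitrarily. Such edges avoid $B^{(0)}$, so there are $O(N)$ of them.
* Otherwise, its *type* is the largest $j$ for which it meets $B^{(j)}$. Assign it to an end in that set.

There are $O(N\log h_j)$ edges of type $j$. For $j<J$, this is because they avoid $B^{(j+1)}$. For $j=J$, it is because their number is at most $n|B^{(J)}|$ and $h_J>n/2$.

Edges of type $j$ are assigned only to vertices of $B^{(j)}$. By subadditivity of the square root and Cauchy–Schwarz,
$$\frac1N\sum_u\sqrt{a(u)}\le O(1)+\frac1N\sum_{j=0}^J\sqrt{|B^{(j)}|\cdot O(N\log h_j)}=O\Big(1+\sum_{j=0}^J\frac{\log h_j}{\sqrt{h_j}}\Big)=O(1).$$
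By Lemma 6, there is $\rho<1$, depending only on $p$, such that
$$\|f-T_\rho f\|_2^2\le1-\langle f,T_\rho f\rangle\le\gamma^2/4 .$$
The first inequality here follows from the Fourier expansion, since $(1-\rho^k)^2\le1-\rho^k$.

Since $|B^{(J)}|=o(N)$, we have $\langle f,A\chi\rangle=\|A\chi\|_1\ge3\gamma/2$ for large $n$. The operators $A$ and $T_\rho$ are commuting self-adjoint contractions, so
$$\|T_\rho\chi\|_2\ge\langle f,AT_\rho\chi\rangle=\langle T_\rho f,A\chi\rangle\ge\tfrac32\gamma-\tfrac12\gamma=\gamma .$$

This holds for every assignment of signs to the clusters. Square it and average over independent uniform signs. By hypercontractivity,
$$\gamma^2\le\sum_{\mathcal C}\|T_\rho\mathbf 1_{\mathcal C}\|_2^2\le\sum_{\mathcal C}\Big(\frac{|\mathcal C|}N\Big)^{2/(1+\rho^2)}\le\Big(\max_{\mathcal C}\frac{|\mathcal C|}N\Big)^{(1-\rho^2)/(1+\rho^2)},$$
where $\mathcal C$ ranges over the clusters. So we may take $c(p)=\gamma^{2(1+\rho^2)/(1-\rho^2)}$.

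This proves $p_{\rm giant}\le1/2$. The reverse inequality is known [3, 5]. ∎

## 6. Proof of Theorem 3(b)

We adapt the construction of [6, 8]. Let $1/2<p\le p_*$, and put
$$r=\frac{1-p}{\sqrt p},\qquad b=\frac{\sqrt{2p-1}}{\sqrt p}.$$
The function $1-p+\sqrt{2p-1}-\sqrt p$ is increasing on $(1/2,p_*]$ and vanishes at $p_*$. Hence $r+b\le1$.

Split $Q_n$ into two opposite facets, left and right, and give the vertices independent states.

* A left vertex is red with probability $r$, blue with probability $b$, and blank otherwise.
* A right vertex is blue with probability $\sqrt p$, and blank otherwise.

An edge inside either facet is open if its ends are both red or both blue. An edge between the facets is open unless it joins red to blue. This model is 1-independent. Since $r^2+b^2=p$ and $r\sqrt p=1-p$, every edge is open with probability exactly $p$.

A blank vertex has exactly one open edge, the one to its partner in the other facet. So no cluster contains both red and blue vertices, and a cluster containing neither has two vertices. We apply the law of large numbers to the $N/2$ independent pairs of partners.

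The proportion of vertices in clusters containing red tends in probability to
$$\tfrac12r(2-\sqrt p)\le\tfrac12\big(\sqrt2-\tfrac12\big)<\tfrac12 .$$
Here we used that the left side is decreasing in $p$.

The proportion of vertices in clusters containing blue tends in probability to
$$\tfrac12\big[b(2-\sqrt p)+\sqrt p\,(2-r-b)\big]=\frac{(1+\sqrt p)^2-2}2+\Big(\frac1{\sqrt p}-1\Big)\sqrt{2p-1}.$$
Since $1+\sqrt p\le\sqrt3$ and $p>1/2$, this is at most $\frac12+(\sqrt2-1)\sqrt{2p-1}$, which is strictly less than $\theta(p)$. ∎

## 7. What remains open

Falgas-Ravry and Pfenninger [8] also conjectured that $p^+(\mathbb Z^d)=4-2\sqrt3$ for some finite $d$. Theorem 1 shows that the difference is $O(d^{-1/2}\log d)$, but does not decide whether it vanishes. The best constant $c(p)$ in Theorem 2 also remains unknown for $1/2<p\le4-2\sqrt3$.
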